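\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{emp}[prop]{}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
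\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\hvol}{\widehat{\rm vol}}
\newcommand{\ini}{\mathrm{in}}
\numberwithin{equation}{section}

\title[Boundedness in arbitrary characteristic]{Boundedness of log Fano cone singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the boundedness theorem of Xu and Zhuang for K-semistable log Fano cones to algebraically closed fields of every characteristic. The bounds are uniform in the characteristic and, for the underlying cones, independent of the boundary coefficients. The proof uses neither resolution of singularities nor the minimal model program in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

K-semistable log Fano cones are the basic objects of the local stability theory built on Li's normalized volume \cite{Li18}. In characteristic zero, Xu and Zhuang \cite[Theorem 1.1]{XZ24} proved that they are bounded once one fixes the dimension, a finite coefficient set and a lower bound for the volume. This is the local counterpart of C.~Jiang's theorem on Fano varieties \cite{Jia20}. Their proof uses resolution of singularities, vanishing theorems, bounded complements and the minimal model program. In \cite[Section 2]{XZ26} they ask about K-moduli theory in positive characteristic and over $\bZ$, and point to the lack of resolution and of the minimal model program as the main obstacle.

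We remove the hypothesis on the characteristic from their theorem. Definitions are given in Section \ref{s:prelim}.

\begin{thm}\label{thm:main}
Fix a positive integer $n$, a finite set $I\subseteq[0,1]$ and $\varepsilon>0$. Over an algebraically closed field of any characteristic, the $n$-dimensional K-semistable polarized log Fano cone singularities $x\in(X,\Delta;\xi)$ with coefficients in $I$ and
\[
\hvol(x,X,\Delta)\ge\varepsilon
\]
form a bounded set. Moreover, those in all positive characteristics together are bounded over $\Spec\bZ$.
\end{thm}

The characteristic zero case is the theorem of Xu and Zhuang, and we do not reprove it. In positive characteristic no prime is excluded, and $X$ is not assumed to be $F$-pure or Cohen--Macaulay.

\begin{cor}\label{cor:volumes}
For the cones in Theorem \ref{thm:main}, taken over all fields of positive characteristic, the local volume takes only finitely many values, and the embedding dimension and the multiplicity are bounded.
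\end{cor}

In characteristic zero the stable degeneration theorem extends this corollary to all klt singularities \cite[Theorems 1.2 and 1.3]{XZ24}, and Han, Liu and Qi \cite{HLQ24} went on to prove the ACC for local volumes with DCC coefficients. We do not prove stable degeneration in positive characteristic, so our results concern cones only. Related work in characteristic $p$ includes boundedness results for Fano type threefolds when $p$ is large \cite{Jia26}, Izumi type estimates for strongly $F$-regular rings \cite{LP26}, and the study of volumes under reduction modulo $p$ \cite{TT26}.

As in \cite[Theorem 1.4]{XZ24}, K-semistability can be relaxed to a lower bound on the volume ratio $\Theta$. For the underlying cone we can also drop the condition on the coefficients.

\begin{thm}\label{thm:general}
Fix $n$ and $\varepsilon,\theta>0$. There is a constant $M_*=M_*(n,\varepsilon,\theta)$ with the following property. Let $x\in(X=\Spec R,\Delta;\xi)$ be an $n$-dimensional polarized log Fano cone singularity over an algebraically closed field of positive characteristic, such that
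\begin{equation}\label{eq:hyp}
A(\xi)=1,\qquad \hvol(x,X,\Delta)\ge\varepsilon,\qquad \Theta(X,\Delta;\xi)\ge\theta .
\end{equation}
Then $R$ is generated by elements of $\xi$-degree at most $M_*$, and the polarized cones $x\in(X;\xi)$ are bounded over $\Spec\bZ$. If the coefficients of $\Delta$ lie in a fixed finite set, then so are the cones $x\in (X,\Delta;\xi)$.
\end{thm}

The first condition in \eqref{eq:hyp} only fixes the scale of $\xi$.

\begin{emp}[Strategy of the proof]
We first show that a filtration which is compatible with the Cartier operator lies, up to a small error, below a divisorial valuation of controlled log discrepancy (Proposition \ref{prop:key}). Compatibility survives flat limits, so this replaces the semicontinuity of log canonical thresholds. It yields uniform Izumi inequalities in every characteristic.

We apply these inequalities to limits of powers of maximal ideals along arcs. The result is an interpolation property for the test ideal $\tau$ of the cone (Proposition \ref{prop:interp}). In particular, $\tau$ is generated in bounded degree up to integral closure. Since $\tau$ may be a proper ideal, this does not yet bound $X$. It does give a bounded variety $W$ with a proper birational morphism to $X$ whose fibers are bounded (Section \ref{ss:model}).

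For a fixed prime $p$, we recover $X$ from $W$ by Keel's semiampleness criterion and Koll\'ar's theorem on finite quotients (Section \ref{ss:keel}). A separate argument treats all large primes at once (Section \ref{ss:large}). It applies \cite{BCHM} to a generic fiber of characteristic zero, following the last step of \cite{XZ24}.
\end{emp}

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and conventions}
Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$. We write $X=\Spec R$ for a normal affine variety of dimension $n$ over $k$, and $K$ for its function field. Valuations are trivial on $k$. A divisorial valuation is one of the form $v=\lambda\ord_E$, with $\lambda>0$ and $E$ a prime divisor on a normal model of $K$. For a nonzero rational $n$-form $\omega$ we put $a_\omega(v)=\lambda(1+\ord_E\omega)$. For a subspace or ideal $U$, we write $v(U)$ for the minimum of $v$ on $U$.

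\subsection{Log Fano cone singularities}
A pair $(X,\Delta)$, with $\Delta\ge0$ and $K_X+\Delta$ $\bR$-Cartier, is klt if every divisorial valuation centered on $X$ has positive log discrepancy $A(v)$. The local volume at a closed point $z$ is
\[
\hvol(z)=\hvol(z,X,\Delta)=\inf_v A(v)^n\vol(v),\qquad \vol(v)=\limsup_{t\to\infty}\frac{\ell(R/\fa_t(v))}{t^n/n!}.
\]
Here $\fa_t(v)=\{f\in R: v(f)\ge t\}$, and $v$ runs over the divisorial valuations centered at $z$. In characteristic zero this agrees with the infimum over all valuations \cite{LX20}.

A \emph{log Fano cone singularity} is a klt pair $(X,\Delta)$ with an effective action of a nontrivial torus $\bT$ preserving $\Delta$, such that one point $x$ lies in every orbit closure. Such an action is called good. A \emph{polarization} is a Reeb vector $\xi$, that is, a real coweight which is positive on all nonzero weights of $R$. It grades $R$ by real degrees. For $f\neq0$, let $\deg f$ and $\wt_\xi(f)$ be the largest and the smallest degree of a component of $f$. We write $R_{\le d}$, $\fc_{\ge m}$, $\fc_{[m,d]}$ for the truncations of $R$ and of a graded ideal $\fc$.

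Invariant Cartier divisors on $X$ are principal. So we can fix a $\bT$-eigenform $\omega$, eigenfunctions $g_i\in R$ and real numbers $r_i$ with
\[
\dv\omega+\Delta=\sum r_i\dv g_i.
\]
Then $A(v)=a_\omega(v)-\sum r_iv(g_i)$, and we use this formula for all divisorial valuations of $K$. Set $A(\xi)=\deg\omega-\sum r_i\deg g_i$. For rational $\xi$ this equals $A(\wt_\xi)$, so it is positive on the Reeb cone. Put
\[
\vol(\xi)=\lim_{d\to\infty}\frac{\dim R_{\le d}}{d^n/n!},\qquad \Theta(X,\Delta;\xi)=\frac{\hvol(x)}{A(\xi)^n\vol(\xi)} .
\]
Approximating $\xi$ by rational vectors shows that $\Theta\le1$. The cone is \emph{K-semistable} if $\Theta=1$.

From now on $A(\xi)=1$. We also fix an eigenfunction $b_0\ne0$, divisible by all $g_i$, such that $X_{b_0}$ is smooth and disjoint from $\Supp\Delta$.

\subsection{Cartier operators}
Let $C$ be the Cartier operator on rational $n$-forms. It preserves the regular forms on a normal variety, is surjective on the smooth locus, and satisfies $a_{C\omega'}(v)\ge a_{\omega'}(v)/p$.

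A \emph{$p$-basis} is a tuple $y\in K^n$ with $dy=dy_1\wedge\dots\wedge dy_n\ne0$. We write $\dlog y=dy/\prod y_i$. Every divisorial $v$ has a $p$-basis with $a_{\dlog y}(v)=0$: take a uniformizer and lifts of a separating transcendence basis of the residue field.

For $Q=p^e$, each $f\in K$ has a unique expansion
\begin{equation}\label{eq:expand}
f=\sum_{0\le u_i<Q}c_u^Q\,y^u,\qquad\text{where}\quad c_u\,dy=C^e\Big(f\prod y_i^{Q-1-u_i}\,dy\Big).
\end{equation}
We write $S_y^e(f)=c_0$, so that $C^e(f\dlog y)=S^e_y(f)\dlog y$. The formula for $c_u$ gives the following.

\begin{lem}\label{lem:expand}
Let $f,h,y_1,\dots,y_n$ be regular functions on a normal affine model of $K$, with $\dv h\ge\dv(dy)$. Then each $hc_u$ is regular. If $\dv f\ge QD$ for an integral divisor $D$, then $\dv(hc_u)\ge D$ whenever $c_u\neq 0$. \qed
\end{lem}

Choose $q=p^e>1$ and $r_i'\ge r_i$ with $(q-1)r_i'\in\bZ$. We call
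\[
\Phi\colon K\to K,\qquad \Phi(f)=C^e\Big(f\prod g_i^{(q-1)r'_i}\,\omega\Big)\Big/\omega
\]
an \emph{admissible operator}. It is additive and $\Phi(g^qf)=g\Phi(f)$. The differences $r_i'-r_i$ can be made arbitrarily small. Define $A_\Phi$ as $A$, with $r_i'$ in place of $r_i$. Then, when $\Phi f\ne0$,
\begin{equation}\label{eq:phi}
v(\Phi f)\ge\frac{v(f)-(q-1)A_\Phi(v)}{q},\qquad \deg\Phi f=\frac{\deg f-(q-1)A_\Phi(\xi)}{q},
\end{equation}
the first for divisorial $v$ and the second for homogeneous $f$. Applying the first to prime divisors of $X$ shows that $\Phi(R)\subseteq R$, and that $\dv f\ge qD$ implies $\dv\Phi f\ge D$ for integral $D$.

For a $p$-basis $y$ put $u_y=(\omega/\dlog y)^{q-1}\prod g_i^{-(q-1)r_i'}$. Then
\begin{equation}\label{eq:uy}
\Phi(u_y)=1,\qquad A_\Phi(v)=a_{\dlog y}(v)+\frac{v(u_y)}{q-1}.
\end{equation}

\subsection{Bounded family}\label{ss:bdd}
\begin{defn}
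A set of polarized cones $x\in(X,\Delta;\xi)$ is \emph{bounded} (resp.\ \emph{bounded over $\Spec\bZ$}) if its members are geometric fibers of finitely many flat families over bases of finite type over the ground field (resp.\ over $\bZ$). Each family is required to carry a section, a fiberwise good action of a split torus $\bT_i$, and an invariant $\bR$-divisor restricting to $\Delta$, with $\xi$ a real coweight of $\bT_i$.
\end{defn}

We do not require the remaining fibers to be klt. In characteristic zero and under our hypotheses, this agrees with the definition in \cite{XZ24}, by Section 2.5 there.

Other data attached to each cone, such as varieties, closed subsets or rational functions, are called bounded if they are geometric fibers of a family of finite type. Subvarieties of bounded degree in a projective space of bounded dimension are bounded over $\bZ$ \cite{Kle71}.

We use Noetherian induction as follows. To prove a bound for bounded data, we may assume that the base is integral and that the points coming from our cones are dense in it. We may then shrink the base and replace it by a generically finite cover. So constructions on the geometric generic fiber spread out to our fibers. Conversely, a constructible property of our fibers holds for the geometric generic fiber.

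\section{Izumi inequalities}

\subsection{From filtrations to valuations}
A \emph{filtration} is a function $F\colon R\to[0,\infty]$ with $F(0)=\infty$, $F(k^*)=0$,
\[
F(f+g)\ge\min\{F(f),F(g)\},\qquad F(fg)\ge F(f)+F(g),
\]
such that $\overline F(f)=\lim F(f^m)/m$ is finite for $f\ne0$. Its ideals are $F^t=\{F\ge t\}$. It is \emph{centered at} a closed point $z$ if $F^t$ is $\fm_z$-primary for all $t>0$; in that case $\vol(F)$ is defined as for valuations. It is \emph{$\kappa$-compatible} if
\[
F(\Phi f)\ge\frac{F(f)-(q-1)\kappa}{q}
\]
for all $f\in R$ and all admissible $\Phi$. By \eqref{eq:phi}, a divisorial valuation $v$ centered on $X$ is $A(v)$-compatible, and $\wt_\xi$ is $1$-compatible.

\begin{prop}\label{prop:key}
Let $F$ be a $\kappa$-compatible filtration centered at $z$, let $0\ne b\in b_0R$ and let $0<\eta<1$. There is a divisorial valuation $v$ centered at $z$ with
\[
v\ge(1-\eta)F\ \text{ on }R,\qquad v(b)\le\overline F(b)+\eta,\qquad A(v)\le\kappa+\eta.
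\]
\end{prop}

We have $A(v)-A_\Phi(v)=\sum(r_i'-r_i)v(g_i)$ and $v(g_i)\le v(b)$. So it is enough to fix $\Phi$ with all $r_i'-r_i$ small and to prove the next two lemmas. The idea of reading log discrepancies from solutions of $\Phi(u)=1$ is due to Cascini, Musta\c{t}\u{a} and Schwede, and was developed by Canton \cite{Can}; compare also \cite{Tem16}.

\begin{lem}
There is a real valuation $\mu\ge F$ of $K$ with $\mu(b)=\overline F(b)$, such that $\mu(u_y)\le(q-1)\kappa$ for every $p$-basis $y$.
\end{lem}

\begin{proof}
Let $\cM$ be the compact space of semivaluations $\mu\colon R\to[0,\infty]$ with $\mu\ge F$. For a nonempty closed $\cK\subseteq\cM$, put $m_\cK(f)=\min_{\mu\in\cK}\mu(f)$. The spectral radius formula \cite[Theorem 1.3.1]{Ber90} says that $m_\cM=\overline F$. Call $\cK$ \emph{good} if
\[
m_\cK(a)\le(q-1)(m_\cK(c)+\kappa)\qquad\text{whenever } a,c\in R \text{ and } \Phi(ac)=c\ne0.
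\]
Such $a,c$ satisfy $\Phi^e(c\,a^{1+q+\dots+q^{e-1}})=c$ for all $e$. Compatibility then gives $F(c)\ge\overline F(a)/(q-1)-\kappa$, so $\cM$ is good.

Suppose that $\cK$ is good and $m_\cK(g)<\infty$, and let $\cK_g\subseteq\cK$ be the set where $\mu(g)$ is minimal. By compactness,
\[
m_{\cK_g}(f)=\lim_{j\to\infty}\big(m_\cK(fg^j)-j\,m_\cK(g)\big).
\]
Applying goodness to the pairs $(ag^{(q-1)j},cg^j)$ shows that $\cK_g$ is good. Decreasing intersections of good sets are good too. By Zorn's lemma, $\cM_b$ contains a minimal good set. Every $\mu(g)$ is constant on this set, so it is a single point $\mu$.

Suppose that $\fp=\{\mu=\infty\}$ is nonzero. Since $b\notin\fp$, we can choose a smooth closed point of $V(\fp)\cap X_b$, and local coordinates $y$ of $X$ there with $y_1\in\fp$. Then $u_y$ is a local unit times $(\prod y_i)^{q-1}$, so $u_y=a/c^{q-1}$ with $a\in\fp$ and $c\notin\fp$. As $\Phi(ac)=c$, this contradicts goodness. Hence $\mu$ is a valuation. For any $y$, write $u_y=a/c^{q-1}$ with $a,c\in R$. Then $\Phi(ac)=c$, and goodness gives $\mu(u_y)\le(q-1)\kappa$.
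\end{proof}

\begin{lem}
For $\mu$ as above and $0<\eta<1$, there is a divisorial valuation $v$ with $v\ge(1-\eta)\mu$ on $R$, $v(b)\le\mu(b)+\eta$ and $A_\Phi(v)\le\kappa+\eta$.
\end{lem}

\begin{proof}
Let $\delta>0$ be small. Choose $y$ such that $\mu(u_y)$ is within $(q-1)\delta$ of its supremum over all $p$-bases, and put $D_i=y_i\partial/\partial y_i$. If $D_if\ne0$, replacing $y_i$ by $f$ multiplies $u_y$ by $(f/D_if)^{q-1}$. Hence $\mu(D_if)\ge\mu(f)-\delta$ for all $f\in K$. Since $S_y(f)^p=\prod_i(1-D_i^{p-1})f$, iteration gives
\begin{equation}\label{eq:almost}
\mu(S_y^ef)\ge p^{-e}\mu(f)-n\delta\qquad(f\in K,\ e\ge1).
\end{equation}

Suppose first that $\mu$ is discrete. For small $\delta$ the $D_i$ do not decrease $\mu$. The projections onto the summands $K^py^u$ are polynomials in the $D_i$, so the basis $y^u$ of $K/K^p$ is $\mu$-orthogonal. The ramification index of $K/K^p$ is $p$, so the residue field has degree $p^{n-1}$ over its $p$-th powers. It therefore has transcendence degree $n-1$, and $\mu$ is divisorial. Formula \eqref{eq:uy}, for a $p$-basis with $a_{\dlog y}(\mu)=0$, shows that $v=\mu$ works.

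Now suppose that the value group is dense. Multiplying the $y_i$ by $p$-th powers does not change $\dlog y$, so we may assume $0<\mu(y_i)<\delta$. Let $B$ be the normalization of $R[y]$, and choose $0\neq h\in B$ with $\dv h\ge\dv(dy)$ on $\Spec B$. Let $b'\in B$ be the product of $b,h,y_1$ and of a numerator and a denominator of $u_y$.

For $t\gg0$, let $Z\to\Spec B$ be the normalized blowup of $\fa=\{f\in B:\mu(f)\ge t\}$, and write $\fa\cO_Z=\cO_Z(-D)$. Choose a component $E$ of $D$ that minimizes $\ord_E(b')/\ord_E(\fa)$. Let $v_t$ be the multiple of $\ord_E$ with $v_t(\fa)=t$.

By this choice, $b'^N$ is integral over $\fa^{Nv_t(b')/t}$ for sufficiently divisible $N$. So $v_t(b')\le\mu(b')$. On the other hand, $g^{\lceil t/\mu(g)\rceil}\in\fa$ for all nonzero $g\in B$ with $\mu(g)>0$, so $\liminf_t v_t(g)\ge\mu(g)$. It follows that
\begin{equation}\label{eq:conv}
v_t(g)\to\mu(g)\quad\text{as } t\to\infty,\qquad\text{for } g=b,\ h,\ y_1,\ u_y .
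\end{equation}

Let $0\ne f\in B$ with $\mu(f)>0$. Choose $m$ and $Q=p^e$ with $m\mu(f)/Q$ slightly larger than $t-\mu(h)+2n\delta$, and expand $f^m$ as in \eqref{eq:expand}. Since $c_u=S^e_y(y^{-u}f^m)$, Lemma \ref{lem:expand} and \eqref{eq:almost} give $hc_u\in\fa$. So $mv_t(f)\ge Q(t-v_t(h))$. With \eqref{eq:conv} we get, for $t\gg0$,
\begin{equation}\label{eq:lower}
v_t\ge\frac{t-v_t(h)}{t-\mu(h)+2n\delta}\,\mu\ge\Big(1-\frac{(2n+1)\delta}{t}\Big)\mu\qquad\text{on }B.
\end{equation}

It remains to bound $a_{\dlog y}(v_t)$, for which we use a standard regularity argument (cf.\ \cite{Kee08}). The line bundle $\cO_Z(-D)$ is ample and globally generated, and the fibers of $Z\to\Spec B$ have dimension less than $n$. By Serre vanishing and Castelnuovo--Mumford regularity, the $e$-th Frobenius pushforward of $\omega_Z(-np^eD)$ is globally generated for $e\gg0$. So there is a section $f_e\dlog y$ of $\omega_Z(-np^eD)$ such that, for $f=S_y^e(f_e)$, the form $f\dlog y$ generates $\omega_Z(-nD)$ at the generic point of $E$.

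Choose $0\ne c\in B$ with $c\,\omega_Z\subseteq\cO_Z\dlog y$. Then $cf_e$ is integral over $\fa^{np^e}$, and \eqref{eq:almost} gives $\mu(f)\ge nt-(n+1)\delta$ for $e\gg0$. Since $hf\in B$, it follows from \eqref{eq:lower} and \eqref{eq:conv} that
\[
v_t(f)\ge nt-(2n^2+2n+1)\delta-o(1)\qquad(t\to\infty).
\]
We also have $v_t(f)+a_{\dlog y}(v_t)=nt+\gamma_t$, where $\gamma_t$ is the least positive value of $v_t$. For $t\gg0$ we have $\gamma_t\le v_t(y_1)<\delta$, and hence $a_{\dlog y}(v_t)\le7n^2\delta$. By \eqref{eq:uy}, \eqref{eq:conv} and \eqref{eq:lower}, we can take $v=v_t$ with $\delta$ small and $t$ large.
\end{proof}

\subsection{Comparing filtrations}
The next result is a characteristic $p$ version of Zhuang's uniform Izumi inequality \cite[Lemma 3.4]{Zhu24}. The auxiliary filtration in the proof comes from \cite{XZ21}.

\begin{prop}\label{prop:izumi}
Let $F$ and $G$ be filtrations centered at $z$ which are $\kappa$- and $\kappa'$-compatible. Then for all nonzero $f\in R$,
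\[
\hvol(z)\,G(f)\le 2^n\kappa^{n-1}\kappa'\,\vol(F)\,\overline F(b_0f).
\]
If $\nu\ge F$ is a valuation, we may replace $\overline F(b_0f)$ by $\nu(f)$.
\end{prop}

\begin{proof}
The last claim follows by applying the first to powers of $f$. Apply Proposition \ref{prop:key} to $F$, with $b=b_0f$, and to $G$. It then suffices to show
\[
\hvol(z)\,v'(f)\le2^n\vol(v)\,v(f)
\]
for divisorial $v,v'$ centered at $z$ with $A(v)=A(v')=1$. We may assume $a=v(f)>0$. Put $\lambda=1+v'(f)/a$.

Let $H$ be the filtration defined by the ideals $\sum_{0\le s\le t}\fa_s(v)\cap\fa_{t-s}(v')$. Its saturation $\overline H$ is finite, since $v'$ is at most a constant multiple of $v$ \cite{Ree89}. It is $2$-compatible by \eqref{eq:phi}. So $\hvol(z)\le2^n\vol(H)$ by Proposition \ref{prop:key}.

Put $\varphi(t)=\ell(R/(\fa_t(v)+fR))$, a nondecreasing function. Filtering by powers of $f$ gives
\[
\ell(R/\fa_t(v))=\sum_{j\ge0}\varphi(t-ja),\qquad \ell(R/H^t)\le\sum_{j\ge0}\varphi(t-j\lambda a).
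\]
Comparing both sums with the integral of $\varphi$, we get $\vol(H)\le\vol(v)/\lambda$.
\end{proof}

A divisorial valuation is at most a constant multiple of $\deg$ on $R\setminus\{0\}$, because vanishing orders of sections on a projective model grow at most linearly. By Proposition \ref{prop:key}, the same holds for a compatible filtration centered at a point. For either kind of function $F$, and $g$ homogeneous of degree $d$, put
\[
F^{\ini}(g)=\max\{F(g+g'):g'\in R_{<d}\}.
\]
Extend $F^{\ini}$ to $R$ by taking the minimum over homogeneous components. If $F$ is a $\kappa$-compatible filtration centered at a point, then the ideals of $F^{\ini}$ are the ideals of top degree forms of the $F^t$. So $F^{\ini}$ is centered at $x$ and has the same volume as $F$. It is $\kappa$-compatible, since $\Phi$ preserves the order of degrees.

\begin{cor}\label{cor:alpha}
Assume \eqref{eq:hyp} and put $C_0=2^n/\theta$. For a divisorial valuation $v$ of $K$, let $P(v)$ be the least $P\ge0$ with $v\ge-P\deg$ on $R\setminus\{0\}$. Then for all nonzero $f\in R$,
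\begin{equation}\label{eq:alpha}
v(f)\le C_0\,(A(v)+P(v))\deg f .
\end{equation}
Moreover, $\dim R_{\le d}\le(nC_0d+1)^n$, and $\hvol(z)\ge\varepsilon/C_0^n$ for every closed point $z\in X$.
\end{cor}

\begin{proof}
For $s>0$, put $G(g)=v^{\ini}(g)+(P(v)+s)\deg g$ on homogeneous elements, and extend by the minimum. This is a filtration centered at $x$. It is $(A(v)+P(v)+s)$-compatible by \eqref{eq:phi}, because $v(g_i)+P(v)\deg g_i\ge0$. Apply Proposition \ref{prop:izumi}, with $F=\wt_\xi$, to the top degree component of $f$, and let $s\to0$. This gives \eqref{eq:alpha}.

If $v$ is centered at $z$, then $P(v)=0$, so $R_{\le d}$ injects into $R/\fa_t(v)$ for $t>C_0A(v)d$. Taking for $v$ the order at a point of $X_{b_0}$ bounds $\dim R_{\le d}$. Letting $d\to\infty$ gives $C_0^nA(v)^n\vol(v)\ge\vol(\xi)\ge\varepsilon$.
\end{proof}

\section{Boundedness}

In this section all cones satisfy \eqref{eq:hyp}. If $n=1$, then $R$ is a polynomial ring on a generator of degree $1/\vol(\xi)\le1/\varepsilon$. So we assume $n\ge2$.

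We will use two remarks repeatedly. First, by the dimension bound in Corollary \ref{cor:alpha}, a birational map given by elements of bounded degree has image of bounded degree, in a space of bounded dimension. Applied to graphs, this shows that elements of $R$ of bounded degree are bounded rational functions on such an image. Second, an element of $R$ which is a bounded rational function of elements of bounded degree has bounded degree, since $\deg$ is additive.

\subsection{Interpolation in the test ideal}
Let $O=k[\![s]\!]$. By an \emph{arc} we mean a $k$-algebra map $\gamma\colon R\to O$ which is either injective, or constant with value in $X_{b_0}$. In both cases the associated $k(\!(s)\!)$-point of $X$ is smooth. An injective arc defines a valuation $\ord_\gamma$. Since $k(\!(s)\!)$ has infinite transcendence degree, any finite jet on a smooth variety dominating $X$ extends to an arc which is injective on $R$.

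Let $I^j\subseteq R\otimes_kO$ consist of the elements vanishing to order at least $j$ at the $k(\!(s)\!)$-point. For an ideal $\fc\subseteq R$, let $\fc^{(j)}_\gamma\subseteq \fc$ be the reduction of $(\fc\otimes O)\cap I^j$ modulo $s$. Let $F_\gamma$ be given by the ideals $F_\gamma^j=R^{(j)}_\gamma$. Such limits of ideals are used in characteristic zero in \cite{LX19}.

Let $O'$ be the perfection of $O$. It is flat over $O$, so we may compute $\fc^{(j)}_\gamma$ using $O'$ and reducing modulo its maximal ideal. An admissible operator extends to $R\otimes O'$ by $\Phi(f\otimes\lambda)=\Phi(f)\otimes\lambda^{1/q}$. Since the point is smooth, with $Q=q^e$ we have
\begin{equation}\label{eq:ord}
\ord(\Phi^ef)\ge\big(\ord f-(Q-1)n\big)/Q,
\end{equation}
where $\ord$ is the vanishing order at the point.

\begin{lem}\label{lem:arc}
$F_\gamma$ is an $n$-compatible filtration of volume $1$, centered at $\gamma(0)$. If $\gamma$ is injective, then $F_\gamma\le\ord_\gamma$.
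\end{lem}

\begin{proof}
The $O$-module $(R\otimes O)/I^j$ is finite and torsion free of rank $\binom{j+n-1}{n}$. This gives the volume, and $F^1_\gamma$ is the ideal of $\gamma(0)$. Compatibility follows from \eqref{eq:ord}. For constant $\gamma$, the function $F_\gamma$ is the order at a smooth point.

Let $\gamma$ be injective and $f\in I^j$. The reduction of $f$ is the $s$-adic sum $\sum_i(-s)^i\partial_s^{(i)}f$, where $\partial_s^{(i)}$ are the Hasse derivatives. For $i<j$ we have $\partial_s^{(i)}f\in I^{j-i}$, which vanishes on $\gamma$. So the reduction has order at least $j$ along $\gamma$. In particular $\overline{F}_\gamma$ is finite.
\end{proof}

Fix an admissible $\Phi$ with $0<A_\Phi(\xi)\le1$. Let $\tau$ be its test ideal, that is, the smallest nonzero ideal with $\Phi(\tau)\subseteq\tau$; see \cite[Section 3]{ST12} for its existence. By minimality, $\tau$ is $\bT$-stable, $\Phi(\tau)=\tau$, and
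\begin{equation}\label{eq:tau}
\tau=\sum_{e\ge e_0}\Phi^e(cR)\qquad\text{for all }0\ne c\in\tau\text{ and all } e_0 .
\end{equation}
Fix a nonzero eigenfunction $b_1\in\tau$.

\begin{prop}\label{prop:interp}
There is an integer $M=M(n,\varepsilon)$ such that, for all arcs $\gamma,\gamma'$, all $m\ge0$ and all integers $j\ge1$,
\[
\tau_{\ge m}=\tau_{[m,m+Mj]}+\Big((\tau_{\ge m})^{(j)}_\gamma\cap(\tau_{\ge m})^{(j)}_{\gamma'}\Big).
\]
\end{prop}

\begin{proof}
Let $G=\min\{F_\gamma,F_{\gamma'}\}^{\ini}$. As before, this is an $n$-compatible filtration centered at $x$, and $\vol(G)\le2$. Comparing it with $\wt_\xi$ by Proposition \ref{prop:izumi}, we get $\overline G(b_0g)\ge c\deg g$ for homogeneous $g$, where $c=\varepsilon/(2^{n+1}n^{n-1})$.

For every $e$ we can write $b_1=\Phi^e(w_e)$ with $w_e\in R$. Then $b_1f=\Phi^e(w_ef^{q^e})$, and compatibility gives $G(b_1f)\ge\overline G(f)-n$. Therefore
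\begin{equation}\label{eq:sesh}
G(b_1b_0g)\ge c\deg g-n\qquad\text{for homogeneous } g .
\end{equation}
Choose $M$ with $c(M-1)>n+1$.

Let $f\in\tau$ be homogeneous of degree $d>m+Mj$. By \eqref{eq:tau}, $f$ is a sum of terms $\Phi^e(b_1^2b_0w)$ of degree $d$. Here $w$ is a scalar times a monomial in fixed homogeneous generators of $R$, and $Q=q^e$ is as large as we wish. Below, $O(1)$ denotes quantities bounded independently of $e$. We have $\deg w\ge Qd-O(1)$, so we can factor $w=ag$ with
\[
\deg a\ge Q(m+1),\qquad\deg g\ge Q(Mj-1)-O(1).
\]
Since $c(Mj-1)>j+n$, inequality \eqref{eq:sesh} gives $G(b_1b_0g)\ge Q(j+n)$ for large $Q$. So $b_1b_0g$ is the top degree form of some $\tilde g\in F_\gamma^{Q(j+n)}\cap F_{\gamma'}^{Q(j+n)}$.

The operator $\Phi^e(b_1a\,\cdot\,)$ maps $R$ into $\tau_{\ge m}$ by \eqref{eq:phi}. Lift $\tilde g$ to $I^{Q(j+n)}$ for each of the two arcs, and apply \eqref{eq:ord}. This shows that
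\[
\Phi^e(b_1a\tilde g)\in(\tau_{\ge m})^{(j)}_\gamma\cap(\tau_{\ge m})^{(j)}_{\gamma'} .
\]
This element agrees with $\Phi^e(b_1^2b_0w)$ up to terms of degree less than $d$. Subtracting these elements from $f$ leaves an element of $\tau_{\ge m}$ of smaller degree. We conclude by induction on the degree.
\end{proof}

\subsection{A bounded proper model}\label{ss:model}
Put $U_1=\tau_{\le2M}$ and $U_2=\tau_{[2M+1,3M+1]}$, and choose $\bT$-eigenbases as coordinates.

\begin{lem}\label{lem:gen}
The linear system $U_1$ is birational. The ideals $\tau$ and $\tau_{\ge2M+1}$ are integral over $U_1R$ and $U_2R$ respectively.
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:interp} with $m=0$, $j=2$ and constant arcs at two points of $X_{b_0b_1}$. It shows that $U_1$ separates points and tangent vectors on this open set.

Now take $j=1$ and $\gamma=\gamma'$ injective. Elements of $\fc^{(1)}_\gamma$ have order greater than $\ord_\gamma(\fc)$. So $\ord_\gamma(\tau_{\ge m})=\ord_\gamma(\tau_{[m,m+M]})$. Taking $\gamma$ transversal to a divisor over $X$ at a general point, we get the same equality for every divisorial valuation centered on $X$.
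\end{proof}

Let $W_0\subseteq\mathbb P(U_1\oplus U_2)$ be the closure of the image of $X$. Let $W$ be the normalization of the open subset of $W_0$ where some $U_1$-coordinate is nonzero. Then $W$ is bounded and birational to $X$.

\begin{prop}\label{prop:model}
The map $\pi\colon W\dashrightarrow X$ is a proper morphism. Its fibers over closed points, viewed as closed subsets of $W$, are bounded.
\end{prop}

\begin{proof}
A divisorial valuation $v$ is centered on $W$ if and only if $v(U_1)\le v(U_2)$. If $v$ is centered on $X$, this inequality holds by Lemma \ref{lem:gen}.

Otherwise $P=P(v)>0$. Define a real valuation by $v'(f)=\min_\chi\{v(f_\chi)+P\deg f_\chi\}$, where the $f_\chi$ are the weight components of $f$. It is nonnegative on $R$, and it takes the value $0$ on an eigenfunction of positive degree. So $v'(U_2)=v'(\tau_{\ge2M+1})=v'(\tau)$, and
\[
v(U_2)\le v'(\tau)-(2M+1)P<v'(\tau)-2MP\le v(U_1).
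\]
Thus the same divisorial valuations are centered on $W$ and on $X$. Hence elements of $R$ are regular on $W$, and $\pi$ is a morphism. It is proper: a nonempty boundary in a compactification of $W$ over $X$ would contain the center of a divisorial valuation.

For the fibers, take a bounded alteration $W'\to W$ with $W'$ smooth \cite{dJ96}. Fix $0\neq f_0\in U_1$. It is a bounded function on $W'$, so there is a uniform $N_0$ with $\ord_wf_0\le N_0$ at all closed points $w\in W'$.

Let $z\in X$ be closed, and let $\gamma$ be an injective arc centered at $z$. By Proposition \ref{prop:izumi}, Corollary \ref{cor:alpha} and Lemma \ref{lem:arc}, there is a uniform $c'\in(0,1]$ with $\ord_{\gamma_1}\ge c'F_\gamma$ for all injective arcs $\gamma_1$ centered at $z$. Hence $\ord_w\ge c'F_\gamma$ for all closed $w\in W'$ over $z$. Fix an integer $j>N_0/c'$ and put $\Lambda=\tau_{\le Mj}\cap F_\gamma^j$. We claim that the fiber of $W'$ over $z$ is
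\begin{equation}\label{eq:fiber}
\{w\in W':\ \ord_wf>N_0\ \text{ for all } f\in\Lambda\}.
\end{equation}
We have just shown that the fiber lies in this set.

Suppose that $w$ lies over $z'\ne z$. Choose an injective arc $\gamma'$ through $w$ with $\ord_{\gamma'}f_0\le N_0$. The ideals $F^j_\gamma$ and $F^j_{\gamma'}$ are comaximal, so some multiple of $f_0$ lies in $F_\gamma^j$ and is congruent to $f_0$ modulo $F^j_{\gamma'}$. By Proposition \ref{prop:interp}, there is then $f\in\Lambda$ with $f-f_0\in F^j_{\gamma'}$. It satisfies $\ord_wf\le\ord_{\gamma'}f\le N_0$, which proves the claim.

The elements of $\Lambda$ have bounded degree. So the sets \eqref{eq:fiber} and their images in $W$ are bounded.
\end{proof}

\subsection{Boundedness in a fixed characteristic}\label{ss:keel}
We use two theorems valid over fields of positive characteristic.

\begin{itemize}
\item (Keel \cite[Theorem 0.2]{Kee99}) A nef line bundle $L$ on a projective scheme is semiample if it is semiample on $\mathbb E(L)$. Here $\mathbb E(L)$ is the reduced closure of the union of the positive dimensional subvarieties on which $L$ is not big.
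\item (Koll\'ar \cite[Theorem 6]{Kol12}) A scheme of finite type has a geometric quotient by any finite set-theoretic equivalence relation. In the affine case, the coordinate ring is therefore finite over its subring of invariants.
\end{itemize}

\begin{prop}\label{prop:fixed}
$R$ is generated in degrees bounded in terms of $n,\varepsilon,\theta$ and $p$.
\end{prop}

\begin{proof}
\emph{Step 1: a bounded $\bG_m$-action.}
The ideal of $W_0$ is generated by forms of bounded degree which are homogeneous for the $\xi$-degrees of the coordinates. Consider the following conditions on a vector of weights for the coordinates: these forms are homogeneous, and every $U_1$-weight is smaller than every $U_2$-weight. This is one of finitely many rational linear systems, and the $\xi$-degrees solve it. So it has a bounded integral solution. This gives a $\bG_m$-action on $W$, and hence on $X=\Spec\Gamma(\cO_W)$.

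Let $W^*\subseteq W$ be the open set where some $U_2$-coordinate is nonzero. The ideals $\tau$ and $\tau_{\ge2M+1}$ agree away from $x$, so $W^*\supseteq\pi^{-1}(X\setminus\{x\})$ by Lemma \ref{lem:gen}. Every orbit $\lambda\cdot w$ has a limit in $W\setminus W^*$ as $\lambda\to0$, so the new action on $X$ is good with vertex $x$. An orbit in $W^*$ has no limit in $W$ as $\lambda\to\infty$, so it misses the complete invariant set $\pi^{-1}(x)$. Thus $W^*=\pi^{-1}(X\setminus\{x\})$.

By the inequalities on the weights, $(\bA^{\dim U_1}\setminus0)\times(\bA^{\dim U_2}\setminus0)$ has a projective geometric quotient by $\bG_m^2$, acting by scaling and by our weights. The quotient $V=W^*/\bG_m$ is finite over it, so $V$ is a bounded projective variety. For a bounded $N$, the functions of weight $Nl$ on $W^*$ are the sections of $L^{\otimes l}$, for a line bundle $L$ on $V$. The functions of positive weight in $R$ show that $L$ is semiample.

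\smallskip
\emph{Step 2: the generic fiber.}
By Proposition \ref{prop:model}, the fibers of $\pi$ belong to a bounded family of closed subsets. They are connected by Zariski's main theorem, and $X$ is affine. So two points of $W^*$ have the same image exactly when they lie on a complete connected member of that family. This defines a constructible relation $\cR$ over the parameter space.

Pass to the geometric generic fiber, as in Section \ref{ss:bdd}, and keep the notation. There $L$ is nef, because it is nef on our fibers. We also have:
\begin{enumerate}
\item $\cR$ is a closed $\bG_m$-invariant equivalence relation, proper over $W^*$.
\item Every complete connected subset of $W^*$ lies in one class.
\item Let $Z\subseteq W^*$ be an invariant closed subvariety such that $Z/\bG_m$ has positive dimension and $L$ is not big on it. Then every point of $Z$ is equivalent to a point lying over any given hyperplane section of $Z/\bG_m$.
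\end{enumerate}
Indeed, each instance of these statements is constructible, so it suffices to check them on our fibers. There (1) and (2) are clear. In (3), all nonempty fibers of $Z\to X$ are complete and of positive dimension. Their images in $Z/\bG_m$ have positive dimension too, so they meet the hyperplane.

\smallskip
\emph{Step 3: invariant functions.}
We claim that, on the generic fiber, every reduced invariant closed $Z\subseteq W^*$ carries homogeneous functions of positive weight which are constant on classes and have no common zero. We argue by induction on $d=\dim Z/\bG_m$.

If $d>0$, form $Z'\subseteq Z$ by replacing each $d$-dimensional component of $Z/\bG_m$ on which $L$ is not big by a hyperplane section. If $d=0$, put $Z'=Z$. The locus $\mathbb E(L|_{Z'/\bG_m})$ has dimension less than $d$. By induction and Keel's theorem, $L$ is semiample on $Z'/\bG_m$.

Let $B$ be the sum of the constants and of the functions of positive weight on $Z'$. It is a finitely generated algebra, and $Z'\to\Spec B\setminus\{0\}$ is proper with connected fibers. By (1) and (2), $\cR$ descends to an equivalence relation on $\Spec B\setminus\{0\}$. Its projections are proper with quasi-affine fibers, hence finite. Its closure adds only the point $(0,0)$, so it is finite over $\Spec B$ by the graded Nakayama lemma. By Koll\'ar's theorem, $B$ is finite over the graded subring of invariants. This proves the claim for $Z'$.

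By (3), an invariant function $f$ on $Z'$ extends uniquely to a set-theoretic invariant function on $Z$. Its graph is the image of $\cR\cap(Z\times Z')$ in $Z\times\bA^1$. The graph is proper over $Z$ and bijective on geometric points, so it maps to $Z$ by a finite universal homeomorphism. Hence some $p$-power of the extension is regular on $Z$. This proves the claim.

\smallskip
\emph{Step 4: conclusion.}
Take $Z=W^*$ and spread out. On our fibers we get bounded homogeneous functions of positive weight on $W^*$ without a common zero. They descend to $X\setminus\{x\}$, and extend to elements of $\fm_x$ since $X$ is normal and $n\ge2$. These elements have bounded $\xi$-degree.

So for a bounded $M'\ge2M$, the elements of positive degree in $R_{\le M'}$ vanish simultaneously only at $x$. Then $X\to\Spec k[R_{\le M'}]$ is finite and birational. Thus $X$ is the normalization of a bounded variety. Therefore $R$ is generated by bounded rational functions, and these have bounded degree.
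\end{proof}

\subsection{Uniformity in the characteristic}\label{ss:large}
The bound above depends on $p$ through the powers of Frobenius in Step 3. To remove this dependence, we first replace $\Delta$ by bounded data.

\begin{lem}\label{lem:compl}
There are $M_1$ and an integer $j$, depending only on $n,\varepsilon,\theta$, with the following property. Put $Y=\Spec k[R_{\le M_1}]$. Then $R_{\le M_1}$ contains a $p$-basis $y$, an element $h\ne0$ and a subspace $\fb\ne0$ such that $X_h=Y_h$, and the function
\[
A^\flat(v)=a_{dy}(v)-v(\fb)/j
\]
is positive on divisorial valuations centered on $Y$ and is at most $1$ on prime divisors of $X$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:gen}, there is a $p$-basis $y$ of eigenfunctions in $R_{\le2M}$. Put $\Gamma=\dv(dy)+\Delta\ge0$ and
\[
J_N=(dy/\omega)^N\prod g_i^{\lceil Nr_i\rceil}\in R.
\]
Then $\dv J_N\ge N\Gamma$, and $\deg J_N\le2nMN+O(1)$ as $N\to\infty$.

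Let $l\ge1$ be an integer and let $Q=q^e$ be large. Since the $y^u$ form a basis of $K/K^Q$, some $h_l=\Phi^e(J_{lQ}\,y^u)$ is nonzero. It is an eigenfunction with
\begin{equation}\label{eq:hl}
\dv h_l\ge\lfloor l\,\Gamma\rfloor,\qquad \deg h_l\le2nM(l+1)+1 .
\end{equation}
Put $h=h_1$ and $d_0=4nM+1$. By Lemma \ref{lem:expand}, the expansion \eqref{eq:expand} of any $f\in R$ satisfies
\begin{equation}\label{eq:cu}
hc_u\in R,\qquad\deg(hc_u)\le d_0+(\deg f)/Q .
\end{equation}
Choose $j>2C_0d_0+1$ and $M_1=d_0(1+2C_0)+2nMj+1$. Taking $Q$ large in \eqref{eq:cu} shows that $X_h=Y_h$.

Let $v$ be divisorial and centered on $Y$. For homogeneous nonconstant $f$, expand $f^m$, with $m\deg f/Q$ slightly less than $M_1-d_0$. By \eqref{eq:cu} we have $v(c_u)\ge-v(h)$, so $mv(f)\ge-Qv(h)$. With \eqref{eq:alpha} this gives
\[
P(v)\le\frac{v(h)}{M_1-d_0}\le\frac{A(v)+P(v)}2 .
\]
Hence $P(v)\le A(v)$, and $|v(f)|\le2C_0A(v)\deg f$ for all nonzero $f\in R$. In particular $A(v)>0$.

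Let $\fb$ be the span of the elements $hc_u$ coming from $f=J_{jQ}$, with $Q$ large. It lies in $R_{\le M_1}$. By Lemma \ref{lem:expand} its elements vanish along $j\dv(dy)$, so $A^\flat\le1$ on prime divisors of $X$. For $v$ centered on $Y$,
\begin{align*}
v(\fb)\le v(h)+\frac{v(J_{jQ})}Q&\le v(h)+j\big(a_{dy}(v)-A(v)\big)+\frac1Q\sum|v(g_i)|\\
&\le j\,a_{dy}(v)-(j-2C_0d_0-1)A(v),
\end{align*}
provided $Q\ge2C_0\sum\deg g_i$. So $A^\flat(v)>0$.
\end{proof}

\begin{prop}\label{prop:uniform}
$R$ is generated in degrees bounded in terms of $n,\varepsilon,\theta$ alone.
\end{prop}

\begin{proof}
The data $(Y,y,h,\fb)$ are bounded over $\bZ$, and we argue by Noetherian induction. If the generic point of the base has positive characteristic, we apply Proposition \ref{prop:fixed}. So assume that it has characteristic zero.

On the geometric generic fiber, take a projective log resolution $Z\to Y$ with $\fb\cO_Z=\cO_Z(-F)$. We arrange that the exceptional locus and the supports of $F$, $\dv h$ and $\dv(dy)$ lie in a simple normal crossing divisor $\Sigma$. Put $\Gamma_0=F/j-\dv_Z(dy)$.

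Spread this out. On our fibers, $A^\flat$ is the log discrepancy function of $(Z,\Gamma_0)$. So the coefficients of $\Gamma_0$ are less than $1$. After further blowups of the generic fiber, the components with positive coefficient are disjoint \cite[Proposition 2.36]{KM98}. Then, on each fiber, every divisor exceptional over $Z$ has $A^\flat>1$.

It follows that every prime divisor of $X$ appears on the corresponding fiber of $Z$. Every prime divisor outside $\Sigma$ appears on $X$, since $X_h=Y_h$. Therefore
\[
R=\Gamma(Z\setminus E,\cO),
\]
where $E$ is the sum of the components of $\Sigma$ that do not appear on $X$. Moreover $\Gamma_0\ge0$ outside $E$. There are finitely many possibilities for $E$, and we treat each in turn.

On the generic fiber, choose a $\bQ$-divisor $D\ge0$ with support $E$ such that $\Gamma_0+D$ has coefficients in $[0,1)$. Choose a general effective $G\sim_\bQ-F/j$ such that $(Z,\Gamma_0+D+G)$ is klt. Then $K_Z+\Gamma_0+D+G\sim_\bQ D$. By \cite[Theorem 1.2]{BCHM}, this pair has a log canonical model over the normalization of $Y$. Let $X'$ be the complement of the image of $D$ in this model. As in \cite[Section 3.3]{XZ24}, $X'$ is a normal affine variety with $\Gamma(\cO_{X'})=\Gamma(Z\setminus E,\cO)$. The morphism $Z\setminus E\to X'$ is an isomorphism over an open set whose complement has codimension at least two.

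Normality of $X'$ and this last property spread out. So on our fibers $\Gamma(\cO_{X'})=\Gamma(Z\setminus E,\cO)=R$. Thus $R$ is generated by bounded rational functions on $Y$, and these have bounded degree.
\end{proof}

We now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:general}]
The bound $M_*$ is Proposition \ref{prop:uniform}. Embed $X$ in $\bA^N$ by an eigenbasis of the positive degree part of $R_{\le M_*}$. By Corollary \ref{cor:alpha}, both $N$ and the degree of $X$ are bounded.

If the coefficients of $\Delta$ lie in a fixed finite set, then for a bounded $l$ the function $h_l$ of \eqref{eq:hl} vanishes on $\Supp\Delta$. When $\Delta\neq0$, we enlarge $M_*$ and take $h_l$ as one of the coordinates. So $(X,\Delta)$ is bounded as well.

Let $\bT'$ be the largest subtorus of $\bG_m^N$ that preserves $X$. The ideal of $X$ is generated in bounded degree, so $\bT'$ is cut out by bounded characters, and there are finitely many possibilities for it. It contains $\bT$, so its action is good. It preserves each component of $\dv h_l$, and hence $\Delta$. Stratifying the parameter space so that the family is flat and $\bT'$ is constant gives the required families.
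\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In positive characteristic, apply Theorem \ref{thm:general} with $\theta=1$. In characteristic zero this is \cite[Theorem 1.1]{XZ24}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volumes}]
The bounds on embedding dimension and multiplicity follow from the embedding above. For a K-semistable cone, $\hvol(x)$ is the minimum of $A(\xi')^n\vol(\xi')$ over the Reeb vectors $\xi'$ of $\bT'$. So it suffices to show that there are finitely many possibilities for this function.

Take $\omega=dy$, for a $p$-basis $y$ chosen among the coordinates. Let $\vol_{\xi'}(D)$ be the $(n-1)$-dimensional volume of an invariant prime divisor $D$, extended linearly. For an eigenfunction $g$ we have $\vol_{\xi'}(\dv g)=\deg_{\xi'}(g)\vol(\xi')$. Hence
\[
A(\xi')=\deg_{\xi'}\omega-\frac{\vol_{\xi'}(\dv\omega+\Delta)}{\vol(\xi')} .
\]
So the function is determined by the weight of $\omega$, the coefficients of $\dv\omega+\Delta$, and the multigraded Hilbert functions of $X$ and of the components of this divisor. By boundedness and generic flatness, these data take finitely many values.
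\end{proof}

\end{document}
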